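\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\F}{{\cal F}}
\newcommand{\G}{{\cal G}}
\newcommand{\M}{{\cal M}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cO}{{\cal O}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\DD}{{\mathbf D}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\sz}[1]{\langle #1\rangle}

\begin{document}

\title{Singular supports and heights\\ of constructible sheaves on arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
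We attach a degree and a height to a constructible complex on a projective space over the ring of integers of a number field. The height measures the singular support on the generic fiber together with the primes of bad reduction.

We prove an arithmetic B\'ezout inequality for the tensor product and deduce bounds for the six operations. This gives a quantitative form of Deligne's generic base change theorem over number rings, uniform in the coefficients and in the number field.
\end{abstract}

Let $E$ be a number field, let $\Lambda$ be a finite field of characteristic $\ell$ and let $\F$ be a constructible complex of $\Lambda$-modules on a scheme of finite type over $\cO_E[1/\ell]$. By theorems of Deligne \cite[1.9, 2.13]{TF}, $\F$ is locally acyclic at almost all primes of $E$, and its direct images commute with reduction modulo almost all primes. These theorems are the usual bridge between characteristic $0$ and characteristic $p$. They give no bound on the exceptional primes, and every operation on sheaves may create new ones. The aim of this article is to bound these primes in terms of singular supports.

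For $\F$ on $\PP^n$, we define a degree $\deg\F$ and a height $\hgt\F$ in Definition \ref{dfht}. The degree is that of the singular support on the generic fiber. The height is essentially the height of this singular support plus the sum of $\log Nv/[E:\Q]$ over the primes $v$ of bad reduction. The main result, Theorem \ref{main}, contains the inequalities
\begin{equation}\label{intro}
\begin{aligned}
\deg(\F\otimes\G)&\le c_n\,\deg\F\cdot\deg\G,\\
\hgt(\F\otimes\G)&\le c_n\,(\deg\F\cdot\hgt\G+\hgt\F\cdot\deg\G).
\end{aligned}
\end{equation}
No transversality or tameness is assumed. The constant $c_n$ depends only on $n$, and not on $E$, on $\Lambda$ or on the ranks of the sheaves. The product of a degree and a height in the second inequality is unavoidable (Remark \ref{sharp}).

Bounds of the same form follow for the six operations (Corollary \ref{six}), and hence for the primes at which $Ru_*$ fails to commute with reduction (Corollary \ref{gbc}). We bound the height of a constant sheaf by the degree and height of the equations of its support (Proposition \ref{const}). Consequently, for any complex built from constant sheaves by a fixed sequence of operations, the logarithm of the product of the bad primes has a bound which is polynomial in the degree of the equations, linear in their height and independent of $\ell$. We also obtain a bound for Artin conductors (Corollary \ref{cond}). We do not claim that this last bound is optimal, and we have not computed the constants $c_n$.

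The model for (\ref{intro}) is the quantitative sheaf theory of Sawin, written with Forey, Fres\'an and Kowalski \cite{QST}. It bounds Betti numbers under the six operations over a field, using the singular support of Beilinson \cite{Be} and the characteristic cycle of Saito \cite{CC}, and it contains a quantitative generic base change theorem over a field. Its invariant is geometric and does not detect bad primes. Over $\Z$, finite exceptional sets independent of $\ell$ are constructed in \cite{KL} and \cite{Or}, and the generic constancy of singular supports is proved in \cite{HY}. Bonolis, Kowalski and Woo \cite{BKW} control the exceptional primes in stratifications of exponential sums for the members of a fixed algebraic family. A classical prototype of our bounds is the arithmetic Nullstellensatz \cite{KPS}, which treats the constant sheaf on a scheme with empty generic fiber.

The first difficulty is to find the right notion of good reduction. Saito observed in \cite[Remark 3.1.6]{FT} that local acyclicity is too weak to define a micro-support in mixed characteristic, and introduced micro-supports in the Frobenius--Witt cotangent bundle. The existence of the corresponding singular support was recently proved by Ooe and Takeuchi \cite{OT}. Local acyclicity is too weak for our purpose as well. Two locally acyclic sheaves on $\PP^1$, whose singular points stay apart modulo $p$, can have a tensor product which is not locally acyclic. We therefore require in addition that the cohomology of the generic linear sections be unramified. Remark \ref{rmkFW} compares this condition with \cite{FT}.

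The central local result is Theorem \ref{restr}. If $\F$ has good reduction, its restriction to a linear subspace is locally acyclic unless the prime divides the initial form of a discriminant attached to the singular support. The proof combines the deformation to the normal cone, as in \cite{Ve}, with Radon transforms, which reduce the problem to Abhyankar's lemma. The product formula then bounds the exceptional primes by the height of the discriminant. This height is controlled by the estimates of Kashiwara and Schapira \cite{KS} and by arithmetic intersection theory \cite{BGS}.

\tableofcontents

\section{Good reduction}\label{s1}

This section is local at one prime. Section \ref{s11} collects properties of generic linear sections over a field. In Section \ref{s12} we define good reduction and show that it can be tested on a single flag. In Section \ref{s13} we prove the restriction theorem.

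A complex always means an object of $D^b_c(-,\Lambda)$, with $\ell$ invertible on the scheme. It is locally constant if its cohomology sheaves are. For a locally closed subset $X$, we write $\Lambda_X$ for the constant sheaf on $X$ extended by zero. We write $\DD$ for Verdier duality and $\sigma$ for a Segre embedding.

Let $P=\PP^n$ with $n\ge1$. Let $B=GL_{n+1}$ be the scheme of bases $\gamma=(\gamma_0,\dots,\gamma_n)$ of the space of linear forms. For $0\le i\le n$, put
$$L_i(\gamma)=\{\gamma_0=\dots=\gamma_{i-1}=0\}\subset P,\qquad
Q_i=\{(x,\gamma)\mid x\in L_i(\gamma)\}\subset P\times B.$$
The projection $a_i\colon Q_i\to P$ is smooth, and $b_i\colon Q_i\to B$ is proper and smooth. We define the Radon transforms of a complex $\F$ on $P$ by
$$R_i\F=Rb_{i*}a_i^*\F.$$
The stalk of $R_i\F$ at a geometric point $\gamma$ is $R\Gamma(L_i(\gamma),\F)$.

\subsection{Generic linear sections}\label{s11}

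Let $k$ be an algebraically closed field and let $\bar\gamma$ be a geometric generic point of $B_k$. For a complex $\F$ on $P_k$, put
$$V_i^q(\F)=H^q(L_i(\bar\gamma),\F),\qquad e_i(\F)=\sum_q(-1)^q\dim V_i^q(\F).$$
The absolute Galois group of $k(B)$ acts on $V_i^q(\F)$.

\begin{lm}\label{lin}
{\rm 1.} If $V_i^q(\F)=0$ for all $i$ and $q$, then $\F=0$.

{\rm 2.} If $\F$ is perverse, the Galois action on $V_i^q(\F)$ is trivial for $q\ne-i$.

{\rm 3.} The representation $V_i^q(\DD\F)$ is dual to $V_i^{-q-2i}(\F)$.
\end{lm}

\begin{proof}
1. Suppose $\F\neq0$ and let $i$ be the dimension of its support. Then $L_i(\bar\gamma)$ meets the support in a non-empty finite set of points, at which the stalks are non-zero.

2 and 3. We ignore Tate twists. Since the $a_i$ are smooth, the extraordinary restriction of $\F$ to $L_i(\bar\gamma)$ is the ordinary one shifted by $[-2i]$. This gives 3. If $\F$ is perverse, then so is $\F|_{L_i(\bar\gamma)}[-i]$, for the same reason. Apply Artin's vanishing theorem to the affine varieties $L_{j-1}(\bar\gamma)\smallsetminus L_j(\bar\gamma)$ for $j\le i$. We obtain equivariant isomorphisms $V_i^q(\F)\cong H^q(P_k,\F)$ for $q<-i$ and $V_i^q(\F)\cong H^{q+2i}(P_k,\F)$ for $q>-i$.
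\end{proof}

\begin{lm}\label{num}
There are integers $u_{ijj'}$, depending only on $n$ and $m$ and not on $k$, such that
$$e_i(\sigma_*(\F\boxtimes\G))=\sum_{j,j'}u_{ijj'}\,e_j(\F)\,e_{j'}(\G)$$
for all complexes $\F$ on $\PP^n_k$ and $\G$ on $\PP^m_k$.
\end{lm}

\begin{proof}
For a complex $\F$ on a smooth projective variety $X$, let $c(\F)\in CH_*(X)$ be the characteristic class \cite[Definition 6.7]{CC}, with its component of dimension $j$ multiplied by $(-1)^j$. It has the following properties.
\begin{itemize}
\item Its component of dimension $0$ has degree $\chi(X,\F)$ \cite[Theorem 7.13]{CC}.
\item For a general hyperplane section $\iota\colon Y\to X$ of class $H$, we have $c(\iota^*\F)=(1+H)^{-1}\iota^!c(\F)$. This follows from \cite[Theorem 7.6]{CC}.
\item We have $c(\F\boxtimes\G)=c(\F)\times c(\G)$. This follows from the same formula for characteristic cycles \cite[Theorem 2.2]{Ext}.
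\end{itemize}
Thus $e_j(\F)$ is the degree of $(H/(1+H))^jc(\F)$. These equations are triangular with diagonal entries $1$, so they express $c(\F)\in CH_*(\PP^n)$ as a universal linear function of the $e_j(\F)$. The same holds for $\G$. Finally $e_i(\sigma_*(\F\boxtimes\G))$ is the degree of $(H/(1+H))^i(c(\F)\times c(\G))$, where $H$ is now the class of $\cO(1,1)$.
\end{proof}

\subsection{Definition and first properties}\label{s12}

In the rest of this section, $\cO$ is a henselian discrete valuation ring with fraction field $K$ of characteristic $0$ and algebraically closed residue field $k$ of characteristic $p>0$, $p\ne\ell$. Put $S=\operatorname{Spec}\cO$.

For a complex $\F$ on a scheme of finite type over $S$, the nearby and vanishing cycles fit in a distinguished triangle $\F_k\to\Psi\F\to\Phi\F\to$. The complex $\F$ is locally acyclic if and only if $\Phi\F=0$. The functor $\Psi$ depends only on $\F_{\bar K}$, and we also apply it to complexes over $\bar K$. We use the following standard facts.
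\begin{itemize}
\item $\Psi$ and $\Phi$ commute with smooth pull-back and proper push-forward.
\item $\Psi$ is perverse t-exact and commutes with external products. The functor $\Phi[-1]$ is t-exact for the perverse t-structure on the total space \cite[\S4]{Il}.
\item The dual of a locally acyclic complex is locally acyclic \cite{LZ}.
\end{itemize}

Let $\xi$ be the generic point of $B_k$. It defines a valuation of $\bar K(B)$ with value group $\Q$. Let $\Pi$ be an inertia group of this valuation in the absolute Galois group of $\bar K(B)$. Since the value group is divisible, $\Pi$ is a pro-$p$ group. The stalk of $\Psi$ at a geometric point over $\xi$ is the cohomology of $\Pi$. Since $\Psi$ commutes with $R_i$, we get
\begin{equation}\label{inv}
V_i^q(\Psi\M)=V_i^q(\M)^\Pi
\end{equation}
for every complex $\M$ on $P_{\bar K}$.

\begin{df}\label{dfgood}
A complex $\M$ on $P_{\bar K}$ is called \emph{stable} if $\Pi$ acts trivially on $V_i^q(\M)$ for all $i$ and $q$. A complex $\F$ on $P_S$ has \emph{good reduction} if $\F$ is locally acyclic and $\F_{\bar K}$ is stable.
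\end{df}

Both notions are invariant under $GL_{n+1}(\cO)$.

\begin{lm}\label{stab}
{\rm 1.} A complex on $P_{\bar K}$ is stable if and only if all the simple constituents of its perverse cohomology sheaves are stable.

{\rm 2.} A perverse sheaf $\M$ on $P_{\bar K}$ is stable if and only if $e_i(\Psi\M)=e_i(\M)$ for all $i$.
\end{lm}

\begin{proof}
Put $N_i^q(\M)=V_i^q(\M)/V_i^q(\M)^\Pi$. Taking $\Pi$-invariants is exact, so $N_i^\bullet$ is a cohomological functor. By Lemma \ref{lin}.2, it is concentrated in degree $-i$ on perverse sheaves. Hence $N_i^{-i}$ is exact on perverse sheaves, and $N_i^{q-i}(\M)=N_i^{-i}({}^p\cH^q\M)$. This proves 1. For perverse $\M$, (\ref{inv}) gives
$$e_i(\M)-e_i(\Psi\M)=(-1)^i\dim N_i^{-i}(\M),$$
which proves 2.
\end{proof}

\begin{pr}\label{perm}
{\rm 1.} Good reduction is preserved by shifts, cones, direct summands and duality, and by passage to subquotients of perverse cohomology sheaves.

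{\rm 2.} If $\F$ on $\PP^n_S$ and $\G$ on $\PP^m_S$ have good reduction, so has $\sigma_*(\F\boxtimes\G)$.
\end{pr}

\begin{proof}
In both parts, local acyclicity follows from the facts recalled above. Stability in 1 follows from Lemmas \ref{stab}.1 and \ref{lin}.3.

For stability in 2, Lemma \ref{stab}.1 reduces us to $\sigma_*(\M\boxtimes\M')$ with $\M$ and $\M'$ stable and perverse. This sheaf is perverse, and its nearby cycles are $\sigma_*(\Psi\M\boxtimes\Psi\M')$. By Lemma \ref{num}, applied over $\bar K$ and over $k$, these two sheaves have the same invariants $e_i$. We conclude by Lemma \ref{stab}.2.
\end{proof}

\begin{pr}\label{crit}
Let $\F$ be a locally acyclic complex on $P_S$. Let $D\subsetneq B_K$ be a closed subset outside which all $R_i\F$ are locally constant on $B_K$, and let $\bar D$ be its closure in $B_S$. The following are equivalent:

{\rm (1)} $\F$ has good reduction.

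{\rm (2)} All $R_i\F$ are locally constant on $B_S\smallsetminus\bar D$.

{\rm (3)} There exists $\gamma\in B(\cO)$ with $\gamma_K\notin D$ such that the specialization morphism $R\Gamma(L_i(\gamma)_k,\F)\to R\Gamma(L_i(\gamma)_{\bar K},\F)$ is an isomorphism for every $i$.

\noindent
The condition on the morphisms in {\rm (3)} holds if all $\F|_{L_i(\gamma)}$ are locally acyclic.
\end{pr}

\begin{proof}
Fix $i$ and put $\G=R_i\F$ and $U=B_S\smallsetminus\bar D$. Then $\Phi\G=0$. We have $\xi\in U$ for reasons of dimension.

(1)$\Rightarrow$(2): By $\Phi\G=0$ and (\ref{inv}), the stalk of $\G$ over $\xi$ maps isomorphically to the geometric generic stalk. Hence the locally constant sheaves $\cH^q\G|_{U_K}$ are unramified at $\xi$. By Zariski--Nagata purity, they extend to locally constant sheaves on $U$.

Let $x$ be a geometric point of $U_k$. The sheaves $\cH^q\G$ are then constant on the Milnor fiber $U_{(x)}\times_S\operatorname{Spec}\bar K$. This fiber is acyclic since $U$ is smooth over $S$. Therefore $\G_x=(\Psi\G)_x\to\G_y$ is an isomorphism for each of its geometric points $y$. It follows that all specialization morphisms of $\G$ on $U$ are isomorphisms, so $\G$ is locally constant on $U$.

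(2)$\Rightarrow$(3): Take any $\gamma\in U(\cO)$.

(3)$\Rightarrow$(1): Let $A$ be the strict local ring of $B_S$ at $x=\gamma_k$. The specialization from $\cH^q\G_x$ to the geometric generic stalk $V_i^q(\F_{\bar K})$ factors through the stalk at $\gamma_{\bar K}$. It is an isomorphism by (3). Hence the absolute Galois group of the fraction field of $A$ acts trivially on $V_i^q(\F_{\bar K})$. Since $A$ is ind-\'etale over $B_S$, this group contains a conjugate of $\Pi$.

The last assertion is the proper base change theorem.
\end{proof}

\begin{cor}\label{smooth}
If $X\subset P_S$ is closed and smooth over $S$, then $\Lambda_X$ has good reduction.
\end{cor}

\begin{proof}
The points of $B(\cO)$ with a given reduction are Zariski dense in $B_K$, so we may choose $\gamma\in B(\cO)$ general in both fibers. By Bertini's theorem, every $X\cap L_i(\gamma)$ is then smooth over $S$. Apply Proposition \ref{crit}.
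\end{proof}

\begin{rmk}\label{rmkFW}
1. Local acyclicity does not imply good reduction. Suppose that $K$ and $\Lambda$ contain the $p$-th roots of unity. Let $\F$ and $\G$ be the Kummer sheaves of rank $1$ and order $p$ defined by $x$ and by $1-x$ on open subsets of $\PP^1_K$, extended by zero to $\PP^1_S$. The $p$-th power map is a homeomorphism on the closed fiber, so $\Psi\F=\Psi\G=0$ and both sheaves are locally acyclic. But $\F\otimes\G$ is not: its closed fiber is $0$ and its generic fiber has Euler characteristic $-1$.

2. Suppose that $\F$ is micro-supported in the sense of \cite{FT} on a closed conical subset $C\subset FT^*P_S|_{P_k}$ of dimension $\le n$, and that $P_S\to S$ is $C$-acyclic. Then $\F$ has good reduction. Indeed, for $\gamma$ with general reduction, the image of $C$ in $F^*T^*P_k$ meets the Frobenius pull-back of the conormal bundle of $L_i(\gamma)_k$ only in the zero section. Hence the pair $P_S\leftarrow L_i(\gamma)\to S$ is $C$-acyclic, and $\F|_{L_i(\gamma)}$ is locally acyclic by \cite[Proposition 3.1.5]{FT}. Proposition \ref{crit} applies. We will not need this remark.
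\end{rmk}

\subsection{Restriction to a linear subspace}\label{s13}

Let $1\le r\le n$ and $Y=\{x_0=\dots=x_{r-1}=0\}\subset P_S$. Put
$$g_t(x)=(tx_0:\dots:tx_{r-1}:x_r:\dots:x_n).$$
Let $\Delta$ be a non-zero polynomial over $K$ in the entries of $\gamma\in B$. We define its \emph{initial form} $\Delta_Y\ne0$ by
\begin{equation}\label{init}
\Delta(\gamma\circ g_t^{-1})=t^{-a}\bigl(\Delta_Y(\gamma)+t\,\Delta'(\gamma,t)\bigr),
\end{equation}
where $a\in\Z$ and $\Delta'$ is a polynomial. The substitution multiplies each monomial by a power of $t$. So $\Delta_Y$ is the sum of some of the terms of $\Delta$. We write $|\Delta|$ for the maximum of the absolute values of the coefficients.

\begin{thm}\label{restr}
Let $\F$ be a complex on $P_S$ with good reduction. Assume that all $R_i\F$ are locally constant on $\{\Delta\ne0\}\subset B_K$. If $|\Delta_Y|=|\Delta|$, then $\F|_Y$ is locally acyclic.
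\end{thm}

\begin{proof}
We may assume $|\Delta|=1$. Let $\cE$ be the pull-back of $\F$ by the smooth morphism $P\times\mathbf G_m\to P$, $(x,t)\mapsto g_tx$, extended by zero to $P\times\A^1$ over $S$.

We first show that $\Phi\cE=0$. This holds where $t\ne0$. Let $\M$ be the restriction of $\Phi\cE$ to $P_k\times\{0\}$, and let $\G_i$ be the Radon transform of $\cE$ on $B\times\A^1$, formed with $t$ as a parameter. Since $\Phi$ commutes with this transform,
\begin{equation}\label{stalk}
V_i^q(\M)=\cH^q(\Phi\G_i)_{(\bar\xi,0)}.
\end{equation}
We have $g_tL_i(\gamma)=L_i(\gamma\circ g_t^{-1})$. Hence $\G_i$ is the pull-back of $R_i\F$ by $(\gamma,t)\mapsto\gamma\circ g_t^{-1}$, extended by zero along $t=0$.

Let $U\subset B_S\times_S\A^1_S$ be the open subscheme where $\Delta_Y+t\Delta'$ is invertible. It contains $(\xi,0)$ because $|\Delta_Y|=1$. By Proposition \ref{crit}, $R_i\F$ is locally constant on the open subscheme of $B_S$ where $\Delta$ is invertible. By (\ref{init}), $\G_i$ is therefore locally constant on $U\smallsetminus\{t=0\}$.

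The scheme $U$ and its divisor $\{t=0\}$ are smooth over $S$. The generic point of the divisor has characteristic $0$, so the sheaves $\cH^q\G_i$ are tamely ramified along it. By Abhyankar's lemma, the extension by zero of such a sheaf is locally acyclic over $S$ \cite[2.1.11]{SGA7}. Thus (\ref{stalk}) vanishes for all $i$ and $q$. Lemma \ref{lin}.1 gives $\M=0$, and so $\Phi\cE=0$.

Now let $\pi\colon P'\to P_S$ be the blow-up along $Y$, so that $P'\subset P\times\PP^{r-1}$. Let $Y'$ be the exceptional divisor and put $\F'=\pi^*(\F\otimes\Lambda_{P\smallsetminus Y})$. Let $W\subset P_S$ be the complement of $Y\cup\{x_r=\dots=x_n=0\}$. Consider
$$\nu\colon W\times\A^1\to P',\qquad (x,t)\mapsto\bigl(g_tx,\ (x_0:\dots:x_{r-1})\bigr).$$
On the chart $x_n=1$, $x_0\ne0$, it is given in the standard coordinates of $P'$ by
$$(tx_0,\ x_1/x_0,\dots,x_{r-1}/x_0,\ x_r,\dots,x_{n-1}),$$
and similarly on the other charts. Hence $\nu$ is smooth, its image contains $Y'$, and $\nu^{-1}(Y')=\{t=0\}$. In particular $\nu^*\F'=\cE|_{W\times\A^1}$, so $\Phi\F'$ vanishes on $Y'_k$. It vanishes outside $Y'_k$ because $\Phi\F=0$.

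Therefore $R\pi_*\F'=\F\otimes\Lambda_{P\smallsetminus Y}$ is locally acyclic. So is the cone $\F\otimes\Lambda_Y$ of its morphism to $\F$.
\end{proof}

\section{Heights of singular supports}\label{s2}

This section takes place over a number field $E$. In Section \ref{s21} we record how degrees and heights of closed subsets behave under fixed morphisms. In Section \ref{s22} we apply this to singular supports and to the polynomial $\Delta$ of Theorem \ref{restr}.

We record a degree $a$ and a height $b$ as the element $a+b\varepsilon$ of $\mathbf R[\varepsilon]/(\varepsilon^2)$, and we compare such elements coefficientwise. Their product
$$(a+b\varepsilon)(a'+b'\varepsilon)=aa'+(ab'+ba')\varepsilon$$
has the shape of (\ref{intro}). The notation $x\ll y$ means $x\le cy$, where $c$ depends only on the ambient varieties and on the fixed morphisms over $\Q$ which occur. It never depends on $E$, on $\Lambda$, or on the closed subsets and complexes considered.

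\subsection{Heights of closed subsets}\label{s21}

We give the line bundles on products of projective spaces over $\cO_E$ their Fubini--Study metrics. Heights of cycles are the arithmetic intersection numbers with these bundles, divided by $[E:\Q]$. We write $h_M$ when all factors equal $M$, and $\deg_M$ for the degree of the generic fiber. For a polynomial $\Delta$, we write $h(\Delta)$ for the absolute logarithmic Weil height of the projective point formed by its coefficients. We use the following facts from \cite[\S\S2.3, 3.2, 3.3]{BGS}.
\begin{itemize}
\item[(H1)] The mixed heights of an effective cycle with respect to the bundles $\cO(a,b)$, $a,b\ge0$, are non-negative. A cycle of degree $\delta$ in the fiber at $v$ has height $\delta\log Nv/[E:\Q]$.
\item[(H2)] Let $s$ be a section of $M=\cO(a,b)$, non-zero on an integral subscheme $Z$ and of sup norm $\le e^\eta$ at all infinite places. Replacing one factor $M$ in a mixed height of $Z$ by intersection with $\operatorname{div}s$ increases it by at most $\eta$ times the degree of $Z_E$ with respect to the other factors.
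\item[(H3)] For $Z\subset\PP^a$ and $Z'\subset\PP^b$ integral and flat, the only mixed heights of $Z\times Z'$ with respect to $\cO(1,0)$ and $\cO(0,1)$ which can be non-zero are $h_{\cO(1)}(Z)\deg Z'$ and $\deg Z\cdot h_{\cO(1)}(Z')$.
\item[(H4)] The height of the closure of the hypersurface $\Delta=0$ in $\PP^a_E$ is $h(\Delta)+O(\deg\Delta)$.
\end{itemize}

For each quasi-projective variety $T$ over $\Q$ which occurs, we fix an immersion into a projective space. Products are embedded by $\sigma$. Let $Z\subset T_E$ be closed, and let $Z_j$ be the closures of its irreducible components in the projective space over $\cO_E$. We put
$$\deg Z=\sum_j\deg Z_j,\qquad h(Z)=\deg Z+\sum_jh_{\cO(1)}(Z_j),\qquad \sz Z=\deg Z+h(Z)\,\varepsilon.$$

\begin{lm}\label{calc}
Let $Z\subset T_E$ and $Z'\subset T'_E$ be closed.

{\rm 1.} We have $\sz{Z\times Z'}\ll\sz Z\sz{Z'}$.

{\rm 2.} For a fixed morphism $\varphi\colon T\to T'$, we have $\sz{\overline{\varphi(Z)}}\ll\sz Z$ and $\sz{\varphi^{-1}(Z')}\ll\sz{Z'}$.

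{\rm 3.} If $T=\A^a$ and $Z\ne T_E$, there is a non-zero polynomial $\Delta$ over $E$ vanishing on $Z$ with $\deg\Delta\ll\deg Z$ and $h(\Delta)\ll h(Z)$.

{\rm 4.} Let $d\ge1$ and $\eta\ge0$. Let $X\subset\PP^n_\Z\times\PP^m_\Z$ be defined by any number of forms of bidegree at most $(d,2)$, each having sum of the absolute values of its coefficients at most $e^\eta$. Then
$$\deg X_\Q\ll d^n,\qquad h(X_\Q)+\sum\log p\ll d^n(d+\eta),$$
where the sum is over the primes $p$ whose fiber contains an irreducible component of $X$.
\end{lm}

\begin{proof}
Part 1 is (H3).

For 2 and 4 we use the following estimate. Let $M=\cO(a,b)$ with $a,b\ge1$, and let $X_0$ be an integral closed subscheme of a product of two projective spaces over $\cO_E$. Let $X_j$ be the irreducible components, vertical or not, of a closed subset of $X_0$ defined by sections of $M$ of sup norm $\le e^\eta$, with $\eta\ge0$. Then
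\begin{equation}\label{cut}
\sum\deg_MX_j\le\deg_MX_0,\qquad
\sum h_M(X_j)\le h_M(X_0)+\eta\dim X_0\cdot\deg_MX_0.
\end{equation}
This is trivial if all the sections vanish on $X_0$. Otherwise intersect with one which does not, apply (H1) and (H2), and use induction on the dimension for each component of the intersection.

4. After multiplying the forms by powers of the variables, we may assume that they are sections of $M=\cO(d,2)$. For $X_0=\PP^n\times\PP^m$ we have $\deg_MX_0\ll d^n$ and $h_M(X_0)\ll d^{n+1}$ by (H3). By (H1), degrees and heights with respect to $\cO(1,1)$ are at most those with respect to $M$. Apply (\ref{cut}).

2. The closure of the graph of $\varphi$ in $\PP^a\times\PP^b$ is defined by fixed equations. By 1 and (\ref{cut}), its intersections with $\bar Z\times\PP^b$ and with $\PP^a\times\bar Z'$ have sizes $\ll\sz Z$ and $\ll\sz{Z'}$ respectively. The components we have to bound are projections of some of their components.

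It remains to see that a projection does not increase the height of an integral subscheme. As long as the generic fiber of the projection has positive dimension, intersect with a coordinate hyperplane of the other factor and keep a component with the same image. By (H1) and (H2) with $\eta=0$, the height of the image is at most one mixed height of the subscheme, hence at most its height. The same argument applies to degrees.

3. Each component of $Z$ has a coordinate projection whose image is dense in a hypersurface. Take the product of the equations of these hypersurfaces, and use 2 and (H4). The height of a product of polynomials is at most the sum of the heights plus a constant times the total degree.
\end{proof}

\subsection{Singular supports}\label{s22}

Fix an embedding $E\subset\mathbf C$. Let $X$ be a smooth projective variety over $\Q$ and let $\F$ be a complex on $X_E$. Its micro-support on $X(\mathbf C)$ in the sense of \cite{KS} is Lagrangian \cite[Theorem 8.5.5]{KS}. It is therefore a union of conormal varieties of strata of an algebraic Whitney stratification. We let $C(\F)$ be the smallest closed subset of $T^*X_E$ containing this micro-support and the zero section. It is a finite union of conormal varieties, all of dimension $\dim X$, and $\sz{C(\F)}\ge1+\varepsilon$.

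To obtain statements uniform in $\ell$, we allow $\F$ from now on to be a \emph{family} of complexes, with coefficient fields depending on the member. Operations are performed member by member. In this case $C(\F)$ is the union over the members, and we require it to be a finite union of conormal varieties.

\begin{lm}\label{ss}
{\rm 1.} We have $C(\F')\subset C(\F)$ if $\F'$ is a shift, a direct summand or the dual of $\F$, or a subquotient of some ${}^p\cH^q\F$. For a distinguished triangle $\F'\to\F\to\F''\to$, we have $C(\F)\subset C(\F')\cup C(\F'')$.

{\rm 2.} We have $\sz{C(\F\boxtimes\G)}\ll\sz{C(\F)}\sz{C(\G)}$.

{\rm 3.} For a fixed morphism $\varphi\colon X\to X'$ of smooth projective varieties over $\Q$, we have $\sz{C(R\varphi_*\F)}\ll\sz{C(\F)}$ and $\sz{C(\varphi^*\G)}\ll\sz{C(\G)}$.
\end{lm}

\begin{proof}
1. These properties are standard. The assertion on subquotients holds because the micro-support is detected by vanishing cycle functors, which are t-exact up to shift \cite[\S\S8.6, 10.3]{KS}.

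For 2 and 3, note that if a micro-support lies in an isotropic closed subset $C'$ defined over $E$, then its closure over $E$ is a union of irreducible components of $C'$. So it suffices to bound $\sz{C'}$ for one such $C'$. This argument applies to families as well.

2. Take $C'=C(\F)\times C(\G)$ \cite[Proposition 5.4.1]{KS} and use Lemma \ref{calc}.1.

3. Consider the correspondence $T^*X\leftarrow X\times_{X'}T^*X'\to T^*X'$. The micro-support of $R\varphi_*\F$ lies in the image of the inverse image of $C(\F)$, and this set is isotropic \cite[Propositions 5.4.4, 8.3.11]{KS}. Apply Lemma \ref{calc}.2.

For $\varphi^*$, factor $\varphi$ through its graph. By 2, we may assume that $\varphi$ is a closed immersion. The normal bundle of $T^*_XX'$ in $T^*X'$ contains $T^*X$ as a closed subvariety. Let $C'$ be the intersection of $T^*X$ with the normal cone of $C(\G)$ along $T^*_XX'$. It contains the micro-support of $\varphi^*\G$ and is isotropic \cite[Corollary 6.4.4 and \S8.3]{KS}.

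Let $\tilde T$ be the space of the deformation of $T^*X'$ to that normal bundle. It contains $T^*X'\times\mathbf G_m$ as an open subvariety and $T^*X$ as a closed one. The set $C'$ is the inverse image in $T^*X$ of the closure of $C(\G)\times\mathbf G_m$ in $\tilde T$. Apply Lemma \ref{calc}.2 again.
\end{proof}

\begin{lm}\label{disc}
Let $\F$ be a complex on $P_E$. There is a non-zero polynomial $\Delta$ over $E$ in the entries of $\gamma$, depending only on $C(\F)$, such that all $R_i\F$ are locally constant on $\{\Delta\ne0\}\subset B_E$ and
$$\deg\Delta\ll\deg C(\F),\qquad h(\Delta)\ll h(C(\F)).$$
\end{lm}

\begin{proof}
The complex $R_0\F$ is locally constant. For $i\ge1$, let $T_i$ be the variety of pairs consisting of $\gamma\in B$ and a non-zero conormal vector to $L_i(\gamma)$. It has dimension $\dim B+n$. Its projection to the complement of the zero section of $T^*P$ is equivariant, and the target is homogeneous. Hence the inverse image of $C(\F)$ in $T_i$ has dimension at most $\dim B$. This inverse image is stable under scaling, so the closure $D_i$ of its image in $B_E$ is a proper subset. By Lemma \ref{calc}.2, $\sz{D_i}\ll\sz{C(\F)}$.

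Let $\gamma\notin D_i$, and let $\beta$ be a covector at $\gamma$ in the micro-support of $R_i\F$. By \cite[Propositions 5.4.4, 5.4.5]{KS}, we have $b_i^*\beta=a_i^*\alpha$ at some point of $Q_i$ over $\gamma$, with $\alpha\in C(\F)$. Then $\alpha$ is conormal to $L_i(\gamma)$. So $\alpha=0$, and hence $\beta=0$. Thus $R_i\F$ is locally constant outside $D_i$. Apply Lemma \ref{calc}.3 to the closure of $\bigcup D_i$ in the space of matrices.
\end{proof}

\section{Heights of sheaves}\label{s3}

We combine the two previous sections. Section \ref{s31} proves the main theorem, and Section \ref{s32} extends it to the six operations. Section \ref{s33} bounds the height of a constant sheaf by equations.

Schemes are taken over $\cO_E[1/\ell]$. A complex is locally acyclic, or has good reduction, at a prime $v\nmid\ell$ if this holds over the strict henselization at $v$. For a set $\Sigma$ of primes of $E$, put
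$$w(\Sigma)=\frac1{[E:\Q]}\sum_{v\in\Sigma}\log Nv.$$
The set of primes dividing an integer $a\ne0$ has $w\le\log|a|$.

\subsection{The B\'ezout inequality}\label{s31}

\begin{df}\label{dfht}
Let $\F$ be a complex on $\PP^n$. Let $\Sigma(\F)$ be the set of primes $v\nmid\ell$ at which $\F$ does not have good reduction, and write $C(\F)=C(\F_E)$. We put
\begin{align*}
\deg\F&=\deg C(\F),\\
\hgt\F&=h(C(\F))+\deg\F\cdot\log\deg\F+w(\Sigma(\F)),
\end{align*}
and $\sz\F=\deg\F+\hgt\F\cdot\varepsilon$.
\end{df}

The set $\Sigma(\F)$ is finite. Indeed, $\F$ is locally acyclic at almost all $v$ \cite[2.13]{TF}. Moreover the $R_i\F$ are locally constant on a dense open subscheme of $B$, which contains the generic points of almost all fibers. For a family, $\Sigma(\F)$ is the union over the members, and we require it to be finite. In the next proposition, local acyclicity of a family refers to all its members with $v\nmid\ell$.

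\begin{pr}\label{glob}
Let $\F$ be a complex on $\PP^n$. Let $Y\subset\PP^n$ be defined by linear forms with integer coefficients of absolute value $\le e^\eta$, where $\eta\ge0$. There is a set $\Sigma$ of primes with
$$w(\Sigma)\ll h(C(\F))+(1+\eta)\deg\F$$
such that $\F|_Y$ is locally acyclic at every $v\nmid\ell$ outside $\Sigma\cup\Sigma(\F)$.
\end{pr}

\begin{proof}
Choose a maximal $\Q$-linearly independent subset of the forms, with $r$ elements, and complete it by coordinate functions to a basis. This gives an integer matrix $g$ with $\det g\neq0$ and $\log|\det g|\ll1+\eta$. We put the primes dividing $\det g$ in $\Sigma$. At the other primes $g$ is a change of coordinates, after which $Y=\{x_0=\dots=x_{r-1}=0\}$. The cases $r=0$ and $r=n+1$ are trivial.

Take the polynomial of Lemma \ref{disc}, and let $\Delta$ be its transform by the substitution $\gamma\mapsto\gamma\circ g$. It satisfies the first hypothesis of Theorem \ref{restr} in the new coordinates, and
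$$h(\Delta)\ll h(C(\F))+(1+\eta)\deg\F.$$
We add to $\Sigma$ the primes with $|\Delta_Y|_v<|\Delta|_v$. By Theorem \ref{restr}, it remains to bound their contribution to $w(\Sigma)$.

Scale $\Delta$ so that one coefficient of $\Delta_Y$ equals $1$. This is also a coefficient of $\Delta$, so every local term of $h(\Delta)$ is non-negative. At each of the primes in question we have $|\Delta|_v>1$, so the local term is at least $\log Nv/[E:\Q]$. Their contribution is therefore at most $h(\Delta)$.
\end{proof}

\begin{thm}\label{main}
The implied constants below depend only on $n$ and $m$. The statements hold for families as well as for single complexes.

{\rm 1.} Let $\F$ be a complex on $\PP^n$. We have $\sz{\F'}\le\sz\F$ if $\F'$ is a shift, a direct summand or the dual of $\F$, or a subquotient of some ${}^p\cH^q\F$. For a distinguished triangle $\F'\to\F\to\F''\to$, we have $\sz\F\le2(\sz{\F'}+\sz{\F''})$.

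{\rm 2.} For $\F$ on $\PP^n$ and $\G$ on $\PP^m$, we have $\sz{\sigma_*(\F\boxtimes\G)}\ll\sz\F\sz\G$.

{\rm 3.} For $\F$ and $\G$ on $\PP^n$, we have $\sz{\F\otimes\G}\ll\sz\F\sz\G$.

{\rm 4.} For $\cE$ on $\PP^n\times\PP^m$, we have $\sz{R{\rm pr}_{2*}\cE}\ll\sz{\sigma_*\cE}$, and likewise for ${\rm pr}_1$.
\end{thm}

\begin{proof}
1. This follows from Lemma \ref{ss}.1 and Proposition \ref{perm}.1. For the triangle, use $h(C)\ge\deg C$ and
$$(a+b)\log(a+b)\le a\log a+b\log b+(a+b)\log2.$$

In 2, 3 and 4, the required bounds for the degree and height of the singular support follow from Lemma \ref{ss}. For 4, note that $\cE=\sigma^*\sigma_*\cE$. The bound for the term $\deg\cdot\log\deg$ follows from the bound for the degree, since $1\le c\ll ab$ with $a,b\ge1$ implies $c\log c\ll ab(1+\log a+\log b)$. So only the sets of bad primes remain to be bounded.

2. By Proposition \ref{perm}.2, $\Sigma(\sigma_*(\F\boxtimes\G))\subset\Sigma(\F)\cup\Sigma(\G)$.

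3. Let $\Delta$ be the polynomial attached to $\F\otimes\G$ by Lemma \ref{disc}. The non-zero polynomial $\Delta\cdot\det$ does not vanish at some integer matrix $\gamma$ with entries between $0$ and $\deg\Delta+n+1$. These entries are at most $e^\eta$, where
$$\eta\ll1+\log\deg\F+\log\deg\G.$$

Let $z_{ab}=x_ay_b$ be the Segre coordinates and write $\gamma_j=\sum_a\gamma_{ja}x_a$. For $0\le i\le n$, let $Y_i$ be the linear subscheme defined by
$$z_{ab}=z_{ba}\quad(\text{all }a,b),\qquad \sum_a\gamma_{ja}z_{ab}=0\quad(j<i,\ \text{all }b).$$
Then $\sigma^{-1}(Y_i)$ is the image of $L_i(\gamma)$ under the diagonal. Hence the restriction of ${\cal K}=\sigma_*(\F\boxtimes\G)$ to $Y_i$ is the direct image of $(\F\otimes\G)|_{L_i(\gamma)}$ by a closed immersion.

Let $\Sigma_i$ be the set given by Proposition \ref{glob} for ${\cal K}$ and $Y_i$. Let $v\nmid\ell\det\gamma$ be a prime outside $\Sigma({\cal K})\cup\bigcup_i\Sigma_i$. All the complexes $(\F\otimes\G)|_{L_i(\gamma)}$ are then locally acyclic at $v$. The case $i=0$ says that $\F\otimes\G$ itself is locally acyclic. Since $\Delta(\gamma)\ne0$ in $E$, Proposition \ref{crit} (3)$\Rightarrow$(1) shows that $\F\otimes\G$ has good reduction at $v$. Therefore
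$$w(\Sigma(\F\otimes\G))\ll\hgt{\cal K}+(1+\eta)\deg{\cal K}.$$
By 2 and the bound for $\eta$, this is $\ll\deg\F\cdot\hgt\G+\hgt\F\cdot\deg\G$.

4. Put ${\cal K}=\sigma_*\cE$. Choose an integer basis $\gamma$ for $R{\rm pr}_{2*}\cE$ as in 3, now with $\eta\ll1+\log\deg{\cal K}$. Let $Y_i$ be defined by $\sum_b\gamma_{jb}z_{ab}=0$ for $j<i$ and all $a$. Then $\sigma^{-1}(Y_i)=\PP^n\times L_i(\gamma)$. If ${\cal K}|_{Y_i}$ is locally acyclic at $v$, so is $(R{\rm pr}_{2*}\cE)|_{L_i(\gamma)}$, by properness. Propositions \ref{glob} and \ref{crit} give, as before,
$$w(\Sigma(R{\rm pr}_{2*}\cE))\ll\hgt{\cal K}+(1+\eta)\deg{\cal K}\ll\hgt{\cal K}.$$

The choices of $\Delta$, $\gamma$ and $\Sigma_i$ depend only on the sets $C(-)$. Hence the proof applies to families.
\end{proof}

\begin{rmk}\label{sharp}
The term $\deg\F\cdot\hgt\G$ in (\ref{intro}) has the right order. On $\PP^1$ over $\Z[1/\ell]$, let $\F$ be the constant sheaf on the union of the sections $x=1,\dots,d$. Let $\G$ be the constant sheaf on the section $x=a$, with $a>d$. Then $\deg\F\ll d$, $\deg\G\ll1$ and $\hgt\G\ll\log a$. Every prime $p\neq\ell$ dividing $\prod_{j=1}^d(a-j)$ is bad for $\F\otimes\G$. By the elementary square-free sieve, for infinitely many $a$ this product is square-free up to a bounded factor. For these $a$ we get $\hgt(\F\otimes\G)\ge d\log a-O_{d,\ell}(1)$.
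\end{rmk}

\subsection{The six operations}\label{s32}

Let $X\subset\PP^n$ and $Y\subset\PP^m$ be locally closed subschemes and let $u\colon X\to Y$ be a morphism, with graph $\Gamma\subset\PP^n\times\PP^m$. For a complex $\F$ on $X$, we define $\sz\F$ and $\Sigma(\F)$ by extension by zero to $\PP^n$. We put $\sz X=\sz{\Lambda_X}$ and $\sz u=\sz{\sigma_*\Lambda_\Gamma}$.

\begin{cor}\label{six}
For complexes $\F,\F'$ on $X$ and $\G$ on $Y$, we have
\begin{align*}
\sz{\F\otimes\F'}&\ll\sz\F\sz{\F'},&
\sz{R{\cal H}om(\F,\F')}&\ll\sz X^2\sz\F\sz{\F'},\\
\sz{Ru_!\F}&\ll\sz u\sz\F,&
\sz{Ru_*\F}&\ll\sz X\sz Y\sz u\sz\F,\\
\sz{u^*\G}&\ll\sz u\sz\G,&
\sz{Ru^!\G}&\ll\sz X\sz Y\sz u\sz\G,
\end{align*}
and $\sz{\DD_X\F}\ll\sz X\sz\F$.
\end{cor}

\begin{proof}
Identify complexes with their extensions by zero. Then
$$Ru_!\F=R{\rm pr}_{2*}(\Lambda_\Gamma\otimes(\F\boxtimes\Lambda)),\qquad
u^*\G=R{\rm pr}_{1*}(\Lambda_\Gamma\otimes(\Lambda\boxtimes\G)),$$
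and $\DD_X\F=\Lambda_X\otimes\DD_{\PP^n}\F$. The constant sheaf on a projective space has no bad primes by Corollary \ref{smooth}. So Theorem \ref{main} gives the left column and the last inequality. The right column follows from biduality \cite[4.3]{TF}, which gives $R{\cal H}om(\F,\F')=\DD(\F\otimes\DD\F')$, $Ru_*=\DD Ru_!\DD$ and $Ru^!=\DD u^*\DD$.
\end{proof}

\begin{cor}\label{gbc}
Put $\Sigma=\Sigma(\F)\cup\Sigma(Ru_*\F)$. Then
$$w(\Sigma)\,\varepsilon\ll\sz X\sz Y\sz u\sz\F.$$
At every prime $v\nmid\ell$ outside $\Sigma$, the complexes $\F$ and $Ru_*\F$ are locally acyclic, and the base change morphism $(Ru_*\F)_v\to Ru_{v*}(\F_v)$ to the fiber at $v$ is an isomorphism.
\end{cor}

\begin{proof}
Only the last assertion needs proof. We argue as in \cite[Proposition 1.1.8]{FT}, over the strict henselization $S$ at $v$. Let $i$ and $j$ denote the immersions of the closed and generic fibers, and let $I$ be the inertia group. The class of the closed point of $S$ defines a morphism
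$$\theta_\G\colon i^*\G(-1)[-2]\to Ri^!\G$$
for every complex $\G$ on a scheme of finite type over $S$. If $\G$ is locally acyclic, then $i^*Rj_*j^*\G=R\Gamma(I,\Psi\G)=i^*\G\otimes R\Gamma(I,\Lambda)$, so $\theta_\G$ is an isomorphism.

Under the identification $Ri^!Ru_*=Ru_{v*}Ri^!$, the morphism $\theta_{Ru_*\F}$ is the twisted and shifted base change morphism followed by $Ru_{v*}\theta_\F$. Both $\theta_\F$ and $\theta_{Ru_*\F}$ are isomorphisms, and the assertion follows.
\end{proof}

\begin{cor}\label{cond}
Let $E=\Q$, let $\F$ be a complex on $\PP^n$, and let $V=H^q(\PP^n_{\bar\Q},\F)$ have dimension $b$. The Artin conductor exponents $a_p(V)$ satisfy
$$\sum_{p\ne\ell}a_p(V)\log p\le2b\hgt\F+b^3\log|\Lambda|.$$
\end{cor}

\begin{proof}
The representation $V$ is unramified at the primes $p\ne\ell$ outside $\Sigma(\F)$. If the image of wild inertia at $p$ has order $p^{c_p}$, then $a_p(V)\le b(1+c_p+1/(p-1))$ by \cite[\S4.9, Proposition 9]{Se}. The product of the $p^{c_p}$ divides the order of $GL_b(\Lambda)$, which is at most $|\Lambda|^{b^2}$.
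\end{proof}

\subsection{Constant sheaves}\label{s33}

We take $E=\Q$. Let $d\ge2$ and $h\ge0$. Let $X=Z\smallsetminus Z'\subset\PP^n_\Z$, where $Z$ and $Z'$ are each defined by any number of forms of degree $\le d$ with integer coefficients of absolute value $\le e^h$. We make no assumption of smoothness, flatness or reducedness.

\begin{pr}\label{const}
The family of the sheaves $\Lambda_X$, for all finite fields $\Lambda$, satisfies
$$\sz X\ll d^n\bigl(1+(d+h)\varepsilon\bigr).$$
\end{pr}

This applies in particular to the graph of a morphism given by polynomials, and so bounds $\sz u$.

\begin{proof}
By Theorem \ref{main}.1 applied to $Z$ and $Z\cap Z'$, we may assume $X=Z$. After multiplying the forms by powers of the variables, we may assume that they all have degree $d$.

Suppose first that $Z$ is defined by one form $f$. Let $W\subset\PP^n\times\PP^{n+1}$ be defined by
$$\phi=y_0f(x)+\sum_{j=0}^ny_{j+1}x_j^d.$$
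It is a projective bundle over $\PP^n_\Z$, so $\sigma_*\Lambda_W$ has no bad primes by Corollary \ref{smooth}. The set $C(\Lambda_W)$ is the union of the zero section and the conormal bundle of $W$. Over a standard affine chart, the conormal bundle is the projection of
$$\{(x,y,\alpha,\lambda)\mid\phi=0,\ \alpha=\lambda\,d\phi\}.$$
These equations have degree $\le d$ in $x$ and degree $\le2$ in the other variables. Lemmas \ref{calc}.4, \ref{calc}.2 and \ref{ss}.3 give $\sz{\sigma_*\Lambda_W}\ll d^n(1+(d+h)\varepsilon)$. For $y=(1:0:\dots:0)$, we have
$$\Lambda_Z=R{\rm pr}_{1*}(\Lambda_W\otimes\Lambda_{\PP^n\times\{y\}}).$$
Theorem \ref{main} now gives the assertion for $Z$.

In general, the forms generate a lattice of rank $s\le(d+1)^n$. Choose $s$ of them which are linearly independent; they define $Z_\Q$. There are linear combinations $f_0,\dots,f_n$ of these forms, with integer coefficients between $0$ and $d^n$, which also define $Z_\Q$. Indeed, the zero set of $f_0,\dots,f_{j-1}$ has at most $d^n$ geometric components. We choose $f_j$ not vanishing on any of those not contained in $Z$, which amounts to avoiding at most $d^n$ hyperplanes. After $n+1$ steps no such component is left.

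Let $Z^+\supset Z$ be the closed subset of $\PP^n_\Z$ defined by $f_0,\dots,f_n$. By the Mayer--Vietoris resolution, $\Lambda_{Z^+}$ is obtained by a bounded number of cones from the constant sheaves on the hypersurfaces $\prod_{j\in J}f_j=0$, for non-empty $J\subset\{0,\dots,n\}$. These have degree $\le(n+1)d$ and logarithmic height $\ll h+\log d$. So the assertion holds for $Z^+$.

Finally, $Z$ and $Z^+$ coincide over $\Z_{(p)}$ unless the fiber at $p$ contains an irreducible component of $Z^+$. By Lemma \ref{calc}.4, these primes contribute $\ll d^n(d+h)$.
\end{proof}

Together with Theorem \ref{main}.1 and Corollary \ref{six}, this bounds the bad primes of every complex obtained from constant sheaves by the six operations and perverse truncations. We spell out the simplest case which involves a non-proper direct image $Ru_*$.

\begin{cor}
There is an integer $N\ge1$ with
$$\log N\ll d^{2n}(d+h)$$
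such that, for every prime $p\nmid N$, every prime $\ell\ne p$ and every $q$, there are specialization isomorphisms
$$H^q(X_{\bar{\mathbf F}_p},\Z_\ell)\cong H^q(X_{\bar\Q},\Z_\ell),\qquad
H^q_c(X_{\bar{\mathbf F}_p},\Z_\ell)\cong H^q_c(X_{\bar\Q},\Z_\ell).$$
\end{cor}

\begin{proof}
Let $u\colon X\to\PP^n$ be the immersion. We have $Ru_*\Lambda=\DD(\Lambda_X\otimes\DD\Lambda_X)$. Hence $\sz{Ru_*\Lambda}\ll\sz X^2$ for the family of all $\Lambda$. Let $N$ be the product of the primes in $\Sigma(\Lambda_X)\cup\Sigma(Ru_*\Lambda)$. Proposition \ref{const} gives the bound for $\log N$.

Let $p\nmid N$ and let $S$ be the strict henselization at $p$. By local acyclicity, proper base change and Corollary \ref{gbc}, the restriction morphisms from $H^q(X_S,\Z/\ell)$ to the cohomology of both geometric fibers are isomorphisms. Local acyclicity of $\Lambda_X$ gives the specialization isomorphism for $H^q_c$. The same statements follow for $\Z/\ell^a$ by induction on $a$, and for $\Z_\ell$ by passing to the limit.
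\end{proof}

\end{document}
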